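# The Sum Capacity of the Three-User Gaussian Interference Channel to Second Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every choice of constant gains, the sum capacity of the real three-user Gaussian interference channel is shown to be

$$\tfrac34\ln \mathrm{SNR}-\Big(\tfrac{\sqrt3}{4}+o(1)\Big)\sqrt{\ln \mathrm{SNR}}$$

nats per channel use. Interference alignment therefore has an unbounded cost, whose leading constant does not depend on the gains. The rate is achieved by scalar constellations with Gaussian-shaped digits. The converse holds for arbitrary codes of any block length, and rests on a sharp, dimension-free isoperimetric inequality for multiplication by integer polynomials in the presence of noise.

**Index Terms.** Interference channel, interference alignment, sum capacity, Diophantine approximation.

## I. Introduction

For almost all constant gains, the $K$-user Gaussian interference channel has $K/2$ degrees of freedom (DoF). Its sum capacity is thus $\frac K4\ln\mathrm{SNR}+o(\ln \mathrm{SNR})$. The error term is the price of aligning interference, and it governs how slowly the DoF prediction takes hold. For two users it is bounded. This paper determines it for three users, the smallest network in which alignment is needed.

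### A. Related Work

Etkin, Tse and Wang [1] found the two-user capacity to within a constant. Cadambe and Jafar [2] obtained $K/2$ DoF for varying gains, and raised the possibility that three users admit no such approximation by the DoF term. For constant gains, $K/2$ DoF were established in [3] for special matrices and in [4] for almost all matrices. An entropic approach to the DoF was developed in [5].

Our starting point is the paper of Ordentlich and Erez [6], who asked what alignment delivers at finite SNR. They gave explicit rates for rational cross gains. For a generic three-user channel their scheme reaches only $9/8$ DoF, and they anticipated that the partial alignment of [4] would be costly. Constant-gap results, valid outside an outage set, followed for the symmetric channel [7] and the X channel [8]. In those models interference can be aligned exactly. When it cannot, the loss has been bounded for linear beamforming with finite channel diversity [9], [10]. We know of no published converse for unrestricted codes that separates the generic capacity from its DoF term by more than a constant.

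A related square root occurs in additive combinatorics. For transcendental $\lambda$, the least possible ratio $|B+\lambda B|/|B|$ over sets $B\subset\mathbb R$ of a given size is $\exp\Theta(\sqrt{\ln|B|})$, by work of Konyagin and Łaba [11] and Conlon and Lim [12]. Our constellation refines the constructions of [4] and [11].

The converse borrows several ideas:

- Section V combines the minimizer argument of Petridis [13] with the conditioning on sums used by Gowers, Green, Manners and Tao [14].
- The passage to an additive dimension is in the spirit of Hrushovski [15].
- Section IV is modeled on Harder–Narasimhan filtrations, the Le Potier–Simpson estimate and Bogomolov's inequality [16], and on Xu's approach to Nagata's problem [17].
- The covering argument in Appendix A is of the kind introduced by Sprindžuk [18].

### B. Summary of Results

Theorem 1 gives the second-order term of the sum capacity, including its constant. It shows that no constant-gap version of the DoF theorem exists for three users. It also shows that scalar constellations, with interference treated as noise, are optimal to second order.

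Section II fixes notation. Section III states the theorem and proves achievability. Section IV proves the isoperimetric inequality, and Section V deduces the converse from it. Section VI concludes. The longer lemmas are proved in the appendices.

## II. Notational Conventions

Logarithms are natural, and $L=\frac12\ln\mathrm{SNR}$. We write $h$, $H$ and $h_b$ for differential, discrete and binary entropy. A prime on a random vector denotes an independent copy.

For a random vector $S\in\mathbb R^d$ and an independent standard Gaussian $Z$, put
$$\mathcal H(S)=h(S+Z)-h(Z)=H(\lfloor S\rfloor)+O(d).$$
For independent $B,C,E$ we have [19]
$$h(B+C+E)+h(C)\le h(B+C)+h(C+E),\tag{1}$$
$$h(B-E)+h(C)\le h(B+C)+h(C+E).\tag{2}$$
Replacing $C$ by $C+Z$ gives (1) for $\mathcal H$.

Let $\Pi\subset\mathbb R^2$ be a convex body of area $1/(2\ln2)$ with the origin in its interior. Define the set of Laurent polynomials
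$$\mathcal P(y)=\Big\{\sum_{(i,j)\in y\Pi\cap\mathbb Z^2}c_{ij}2^jx^i:\ c_{ij}\in\{0,\pm1\}\Big\}.$$
It has $\exp(y^2/2+O(y))$ elements, as does its subset with $c_{ij}\in\{0,1\}$. By binary expansion, a sum of $e^{o(y)}$ signed monomials from $y\Pi$ lies in $\mathcal P(y+o(y))$.

We also use the body
$$\Omega=\{(i,j):0\le i\le\tfrac13,\ 0\le j\ln 2\le \tfrac12h_b(3i)\}.$$
Since $\int_0^1h_b=\frac12$, a translate of $\sqrt6\,\Omega$ is a valid choice of $\Pi$.

## III. The Sum Capacity at High SNR

### A. Problem statement

Receiver $j\in\{1,2,3\}$ observes $\sum_kh_{jk}X_k$ in unit-variance Gaussian noise. The gains are constant and known everywhere, and each input has average power at most $\mathrm{SNR}$. Let $C_\Sigma$ be the sum capacity under vanishing average error probability.

Rescaling inputs and outputs gives $Y_j=g_jX_j+I_j+Z_j$, where
$$I_1=X_2+X_3,\quad I_2=X_3+\lambda X_1,\quad I_3=X_1+X_2,\qquad 
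\lambda=\frac{h_{21}h_{32}h_{13}}{h_{12}h_{23}h_{31}}.$$
The powers are now $\Theta(e^{2L})$ and the noise variances are $\Theta(1)$. By monotonicity it suffices to treat integer $L$.

### B. Main result and discussion

**Theorem 1.** *For Lebesgue-almost every channel matrix,*
$$C_\Sigma=\tfrac32L-\Big(\tfrac{\sqrt6}4+o(1)\Big)\sqrt L
=\tfrac34\ln\mathrm{SNR}-\Big(\tfrac{\sqrt3}4+o(1)\Big)\sqrt{\ln\mathrm{SNR}}.$$
*The same expansion holds for three times the symmetric capacity. The upper bound holds for almost every $\lambda$ and all nonzero direct gains.*

**Discussion.** Suppose the users send integer polynomials in $\lambda$ with $d$ coefficients. Adding two signals costs a constant per coefficient. Multiplying by $\lambda$ displaces the coefficients, which costs about the entropy of one of them, of order $L/d$. The total is least when $d$ is of order $\sqrt L$. The converse shows that no block code improves on this balance, even in the constant.

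All that we need about $\lambda$ is the following lemma, proved in Appendix A.

**Lemma 1.** *Fix $\Pi$. For almost every $\lambda$ the following hold.*

*(a) As $y\to\infty$, every point of $[-1,1]$ is within $e^{-(1/2-o(1))y^2}$ of some $f(\lambda)$ with $f\in\mathcal P(y)$.*

*(b) Every nonzero $f\in\mathcal P(y)$ has $|f(\lambda)|\ge e^{-(1/2+o(1))y^2}$.*

*(c) Let $\sigma\in(0,1]$ be rational and $a\ge1$ an integer. For large $L$ there is a nonzero $F\in\mathcal P((a+1)\sqrt L)$ with $|F(\lambda)|\le e^{-a\sigma L+o(L)}$ and, for each fixed $j$,*
$$|F^{(j)}(\lambda)|\le|F(\lambda)|\,e^{j\sigma L+o(L)}.$$

### C. Proof of achievability

*Construction.* For large real $\kappa$ let $\varphi_\kappa(p)=\frac\kappa2h_b(p/\kappa)$ and $\sigma_p=e^{\varphi_\kappa(p)}$. For integers $0\le p\le\kappa$, let $a_p$ be independent $\mathcal N(0,\sigma_p^2)$ variables rounded to integers. Put $\Gamma=\max_{p\in[0,\kappa]}\sigma_p|\lambda|^{p/3}$ and
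$$X_{3-j}=\frac{e^L}{\kappa\Gamma}\sum_ia_{3i+j}\lambda^i,\qquad j=0,1,2.$$
The power constraints hold for large $\kappa$. We omit the common scale factor below.

At each receiver, the coefficients of the interference are sums $a_p+a_{p+1}$ over one residue class of $p$ modulo 3. Thus signal and interference both have independent coefficients, each within 1 of a Gaussian of some variance $s_i^2$. Let $E_S$ and $E_I$ be the respective values of $E=\sum_i\frac12\ln(2\pi es_i^2)$. Riemann sums give
$$E_S=\frac{\kappa^2}{12}+\frac\kappa6\ln(2\pi e)+o(\kappa),\qquad E_I=E_S+\frac\kappa6+o(\kappa).\tag{3}$$
For the second formula, note that $\frac12\ln\frac{\sigma_p^2+\sigma_{p+1}^2}{\sigma_p\sigma_{p+1}}$ tends to $-\frac14\ln(u(1-u))$ at $u=p/\kappa$, and this has integral $\frac12$.

Fix $\zeta>0$ and choose $\kappa$ so that $E_S+E_I=L-\zeta\kappa+o(\kappa)$. Then $\kappa\sim\sqrt{6L}$.

*Decoding.* Call an integer vector $(b_i)$ of length $d$ typical if $\sum b_i^2/s_i^2\le d+d^{2/3}$. The receiver looks for typical signal and interference vectors that explain its observation with noise at most $\kappa$. The true pair qualifies with probability $1-o(1/L)$.

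*Analysis of error probability.* We claim that, for $s\le0.6L$, an interval of length $\Gamma e^{-s}$ contains the values of at most
$$\exp(E-s/2+o(\kappa))\tag{4}$$
typical vectors. Let $\nu$ be the product of the discrete Gaussians with parameters $s_i$. Each typical vector has $\nu$-mass at least $e^{-E-o(\kappa)}$. It therefore suffices to bound the $\nu$-probability of the interval for large $s$.

Define $\kappa_1$ by $\kappa_1^2/12=0.9\min(s,\kappa^2/12)$. Let $\theta\kappa$ be the point attaining $\Gamma$, and set $p_0=\theta(\kappa-\kappa_1)$ and $M=\lfloor e^{\varphi_{\kappa-\kappa_1}(p_0)}\rfloor$. Then $M|\lambda|^{p_0/3}=\Gamma e^{O(\kappa_1)}$. Concavity gives
$$\sigma_p\ge Me^{\varphi_{\kappa_1}(p-p_0)},\qquad p_0\le p\le p_0+\kappa_1 .$$

In each such coordinate, tile $\mathbb Z$ by blocks of $M$ interleaved progressions, each with step $M$ and $\lceil e^{\varphi_{\kappa_1}(p-p_0)}\rceil$ terms. By unimodality, the largest masses in these progressions sum to $O(e^{-\varphi_{\kappa_1}(p-p_0)})$. Use singletons in the other coordinates.

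By Lemma 1(b) for $\sqrt6\,\Omega$, the values within one product cell are $\Gamma e^{-(1+o(1))\kappa_1^2/12}$-separated. The interval meets each cell at most once, so its probability is at most $e^{-(1-o(1))\kappa_1^2/12}\le e^{-s/2}$. This proves (4).

Now average $g_j$ over a bounded interval. A wrong signal differs from the true one by about $\Gamma e^{-s}$, where $-O(\ln\kappa)\le s\le0.6L$ by Lemma 1(b). It can cause an error only if the interference differs by $O(\Gamma e^{-s})$ and $g_j$ lies in a set of measure $O(\kappa^2e^{s-L})$. Summing (4) over integers $s$ bounds the average probability of this event by
$$\exp(E_S+E_I-L+o(\kappa))=e^{-\zeta\kappa+o(\kappa)}.$$

By Markov's inequality and Borel–Cantelli, the error probability is $o(1/L)$ for almost every $g_j$. Since $H(X_j)\ge E_S$, Fano's inequality and (3) give
$$I(X_j;Y_j)\ge \frac L2-\frac\kappa{12}-\frac{\zeta\kappa}2-o(\kappa).$$
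Independent random codes achieve these three rates. Letting $\zeta\to0$ proves the lower bound. ∎

## IV. An Isoperimetric Inequality

### A. Problem statement

Let $\Pi$ be a dilate of a lattice polygon, and let $\lambda$ satisfy Lemma 1. Let $L\to\infty$ along a nonprincipal ultrafilter, identifying sequences that agree along it.

For $k\ge0$, let $A_k$ be the $\mathbb Q$-span of the sequences $(f_L)$ with $f_L\in\mathcal P((k+o(1))\sqrt L)$. Then $A_kA_l\subset A_{k+l}$, so $A=\bigcup A_k$ is a ring.

For a sequence of reals $c$, put $\operatorname{val}(c)=-\lim L^{-1}\ln|c_L|$. Let $\mathcal O$ be the ring $\{\operatorname{val}\ge0\}$, and let $\varpi=(e^{-L})$. Evaluation at $\lambda$ maps $A$ to $\mathcal O$, and we write $\operatorname{val}(f)=\operatorname{val}(f(\lambda))$. The ring $\mathcal O/\varpi$ represents real numbers seen down to the noise level.

Codes will give rise to groups that carry an additive dimension. We work with these axiomatically, since the proof uses duality.

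**Definition.** A *dimension category* is an abelian category with a function $\dim$ from objects to $[0,\infty)$ that is additive on short exact sequences and vanishes only on zero. We require every family of subobjects to have a sum and an intersection, whose dimensions are the limits over finite subfamilies. A *module* is an object with a ring action.

The reader may think of finite-dimensional vector spaces. Three standard constructions are used.

1. The opposite of a dimension category is a dimension category.
2. Given a sequence of abelian categories with additive dimensions, form their ultraproduct, keep the objects of finite dimension, and take the quotient by those of dimension zero. This is a dimension category, because a diagonal choice supplies the limit of any monotone sequence of subobjects.
3. We allow formal direct limits $\varinjlim B_i$, of possibly infinite dimension $\sup_i\inf_j\dim\operatorname{im}(B_i\to B_j)$. This extension is additive and continuous under increasing unions. Objects of dimension zero are again discarded.

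### B. Main result and discussion

**Theorem 2.** *Let $N$ be an $\mathcal O/\varpi$-module in a dimension category, $U\subset N$ an $A_0$-submodule, and $g$ a unit of $\mathcal O$. For $t=m^{-4}$ and integers $m\to\infty$,*
$$\dim(A_tU)-\dim U\ \ge\ 2t\,[\dim(U+gU)-\dim U]-o(t)\dim N,$$
*uniformly in the category and in $N$, $U$ and $g$.*

**Discussion.** The left side, divided by $t$, is a perimeter, and measures misalignment. The bracket measures how well a receiver separates signal from interference. For the scalar code $U=A_1$, the normalized log-cardinality of $A_k$ is $k^2/2$ and the bracket is $\frac12$. The two sides then agree to first order.

### C. Proof of Theorem 2

We begin with two lemmas on the ring $A$, proved in Appendix B.

**Lemma 2.** *There is an integer $c$ with the following property. For every $\tau>0$ there are $\alpha,\beta\in A_\tau$ such that, with $\iota=1\in A_\tau$, the Koszul complex of $(\alpha,\beta,\iota)$,*
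$$0\to A_{k-3\tau}\to A_{k-2\tau}^3\to A_{k-\tau}^3\to A_k\to0,$$
*is exact for all $k\ge c\tau$.*

A hat denotes localization at the elements of $A$ of valuation zero. Localization is exact and does not increase dimension. Let $\mathfrak a_\ell=\{f\in\hat A:\operatorname{val}f\ge\ell\}$ and $\mathfrak a=\mathfrak a_1$.

**Lemma 3.**

*(a) If an $\hat A$-module killed by $\mathfrak a_\ell$ is generated by $W$, and $\dim A_kW<\infty$ for some $k>\sqrt{2\ell}$, then the module equals $A_kW$.*

*(b) There is $e\in A_0$ of valuation zero such that $eA\subset A_k+\mathfrak a_\ell$ whenever $k>\sqrt{2\ell}$.*

*(c) For each integer $\ell\ge1$ there are $P,Q\in A$ with $\mathfrak a=(P,Q)$ and $\mathfrak a_\ell=(P,Q^\ell)$. Taylor expansion in $z=x-\lambda$ identifies $\hat A/\mathfrak a^b$ with $\mathcal O[[z]]/(\varpi,z)^b$ for every $b$.*

A *regular pair* of degree $p=jp_0$ is a pair
$$f_1=(e\alpha-\alpha_0)^j,\qquad f_2=(e\beta-\beta_0)^j.$$
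Here $\alpha,\beta$ come from Lemma 2 with $\tau=p_0\in\{1,2\}$, and $\alpha_0,\beta_0\in A_k$ for some $k<p_0$. By Lemma 3(b), $\mathfrak a^b$ contains regular pairs of arbitrarily large degree. For $\sigma<\frac12$, the ideal $\mathfrak a_\sigma$ contains one of degree 1.

For two elements $f_1,f_2$ acting on $B$, let $\mathrm{Kos}_2,\mathrm{Kos}_1,\mathrm{Kos}_0$ be the homology of
$$B\xrightarrow{(f_1,f_2)}B^2\xrightarrow{(f_2,-f_1)}B.$$
In particular, $\mathrm{Kos}_2$ is their joint kernel.

The next lemma is proved in Appendix C. An almost extremal counterexample to Theorem 2 has nearly constant "curvature" $\epsilon$, and it can be unfolded into a module whose growth is known.

**Lemma 4.** *Suppose Theorem 2 is false. Then there are $v,\Delta,\epsilon\ge0$ with $\Delta<2v$, and an $A$-module $G$, with the following properties. The module is an increasing union of subobjects $G_k$, $k\in\mathbb N$, with $A_lG_k\subset G_{k+l}$, and is generated by one of them. With $r=\epsilon\Delta$:*

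*(a) $\dim G_k\le v+\Delta k+rk^2/2$.*

*(b) $G$ maps onto an $\mathcal O/\varpi$-module $N_0$ of dimension at least $2v$.*

*(c) $\mathrm{Kos}_2(f_1,f_2;G)=0$ for every regular pair.*

*(d) If $r>0$ and the pair has degree at least $1/\epsilon+2$, then $\dim\mathrm{Kos}_1(f_1,f_2;G)\le r/(2\epsilon^2)-v$.*

We will contradict this by enlarging $G$ at the ideal $\mathfrak a$.

**Lemma 5.** *Let $B$ be an $\hat A$-module with no nonzero submodule killed by $\mathfrak a$. Suppose $\dim B/\mathfrak aB\ge n$ and $\dim B/\mathfrak a_\ell B\le r\ell+o(\ell)$. For every integer $b\ge0$ and every $\eta>0$ there is a module $\tilde B\supset B$, isomorphic to a submodule of a finite power of $B$, such that*
$$\mathfrak a^b\tilde B\subset B,\qquad \dim \tilde B/B\ge bn-r\,\frac{b(b+1)}2-\eta .$$

*Proof.* Fix a large $\ell$ and take $P,Q$ from Lemma 3(c). For a module $C$ on which $P,Q$ have no joint kernel, put
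$$C^+=\{(y_1,y_2)\in C^2:Qy_1=Py_2\}.$$
Then $C$ embeds in $C^+$ by $y\mapsto(Py,Qy)$, and $C^+/C=\mathrm{Kos}_1(P,Q;C)$ is killed by $\mathfrak a$. Apply this operation $b$ times, starting from $B$. Stop early if the total dimension gained reaches $bn$.

Otherwise all the homology involved is finite-dimensional. The Koszul Euler characteristic is additive when the second element is replaced by a product. Hence
$$\dim C/\mathfrak aC-\dim C^+/C=\frac{\chi(P,Q^\ell;C)}{\ell}\le\frac{\dim C/\mathfrak a_\ell C}{\ell}\le\frac{r\ell+o(\ell)+bn}{\ell}.$$
Also $\dim C^+/\mathfrak aC^+\ge\dim C^+/C$. The $i$th step therefore gains at least $n-ir-o(1)$ as $\ell\to\infty$. Sum over $i$. ∎

We now show that $\Delta\ge2v$ in Lemma 4, which proves Theorem 2.

*Case A: $r>0$.* Put $\mu=1/\epsilon$ and $b=\lfloor\mu\rfloor$. Lemmas 3(a) and 4(a) give $\dim\hat G/\mathfrak a_\ell\hat G\le r\ell+o(\ell)$. By Lemma 4(b) and (c), Lemma 5 applies to $\hat G$ with $n=2v$.

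Take a regular pair in $\mathfrak a^b$ of large degree. The map $y\mapsto(f_1y,f_2y)$ embeds $\tilde B/\hat G$ in $\mathrm{Kos}_1(f_1,f_2;\hat G)$. Lemma 4(d) now gives
$$(2b+1)v\le\frac r2\big(\mu^2+b(b+1)\big)\le\frac r2(2b+1)\mu=\frac{2b+1}2\,\Delta .$$
The middle inequality is $(\mu-b)(\mu-b-1)\le0$.

*Case B: $r=0$.* Fix a large integer $a$ and a rational $\vartheta\in(\frac12,1)$. Let $\sigma_i=\vartheta^{i-1}$ for $i\le s$, where $\sigma_s$ is the first term below $\frac12$.

For $i\le s$, take $F_i$ from Lemma 1(c) at scale $\sigma_i$, and put $(k_i,a_i)=(a+1,a)$. Let $F_{s+1},F_{s+2}$ be a regular pair of degree 1 in $\mathfrak a_{\sigma_s}$. For these two indices put $(k_i,a_i,\sigma_i)=(1,1,\sigma_s)$. In all cases $F_i\in A_{k_i}$, and its $j$th Taylor coefficient has valuation at least $\sigma_i(a_i-j)$.

Let $B_0=G$, and let $B_i\subset B_{i-1}$ be the union of the kernels of the powers of $F_i$. Then $F_i$ is injective on $B_{i-1}/B_i$, and $B_{s+2}=0$ by Lemma 4(c). Put
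$$\Delta_i=\liminf_{k\to\infty}\frac1k\dim\frac{B_{i-1}\cap G_k}{B_i\cap G_k},\qquad\text{so that}\quad\sum_i\Delta_i\le\Delta.$$
Let $n_i$ be the dimension of the corresponding subquotient of $N_0$, so that $\sum n_i\ge2v$. It suffices to prove
$$\vartheta a_in_i\le k_i\Delta_i,\tag{5}$$
since we may then sum over $i$ and let $a\to\infty$ and $\vartheta\to1$.

For $i>1$ write $F=F_{\min(i-1,s)}$ and let $\sigma$ be its scale. Choose a submodule $B\subset B_{i-1}/B_i$, generated at one finite level, whose image in the subquotient of $N_0$ has dimension at least $n_i-\eta$. If $i>1$, we can choose it to be killed by a fixed power $F^d$.

The induced filtration of $B$ grows at most linearly, and $F_i$ is injective. Counting dimensions at large levels gives
$$\dim B/F_i^MB\le Mk_i\Delta_i\quad\text{for every }M.\tag{6}$$
By Lemma 3(a), and because a power of $F_i$ lies in $\mathfrak a$, Lemma 5 applies to $\hat B$ with $r=0$.

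We claim that
$$F_i^M\in\mathfrak a^b+(F^d)\quad\text{with}\quad b=\vartheta a_iM-O(1).\tag{7}$$
For $i=1$ this holds without the term $(F^d)$, by Lemma 3(c).

For $i>1$, Lemma 1(c) says that $F/F(\lambda)$ is a unit of $\mathcal O[[z/\varpi^\sigma]]$. Truncate the inverse of its $d$th power at order $j$ and multiply by $\varpi^{\sigma j}$. This shows that $F(\lambda)^d\varpi^{\sigma j}\in(F^d,z^j)$ in $\mathcal O[[z]]$. Since $\operatorname{val}F<\infty$ by Lemma 1(b), it follows that
$$\varpi^y\in(F^d,z^{\,y/\sigma-O(1)}).$$
Apply this to each Taylor term of $F_i^M$, using $\sigma_i\ge\vartheta\sigma$. Lemma 3(c) then gives (7).

On $\tilde B$, the element $F_i$ is injective and $F^d$ is zero. By (7), multiplication by $F_i^M$ embeds $\tilde B/\hat B$ in $\hat B/F_i^M\hat B$. Thus (6) gives $b(n_i-\eta)-\eta\le Mk_i\Delta_i$. Letting $M\to\infty$ and then $\eta\to0$ proves (5). ∎

## V. Application to the Interference Channel

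Suppose a sum rate of $\frac32L-\gamma\sqrt L$ is achievable for infinitely many $L$, and choose the ultrafilter on these $L$. We show that $\gamma\ge\sqrt6/4$.

Fix a rational $\omega>\sqrt6$ and a polygon $\Pi$, as in Section IV, that has a translate in the interior of $\omega\Omega$. Only countably many polygons are needed, so Lemma 1 holds for all of them for almost every $\lambda$.

### A. Entropies of a good code

For each $L$, take a code of length $n=n_L$ for which the error term in Fano's inequality is $O(n)$. The $X_j$ are now independent random codewords, and
$$nR_j\le\mathcal H(X_j)+O(n),$$
$$nR_j\le\mathcal H(g_jX_j+I_j)-\mathcal H(I_j)+O(n)\le nL-\mathcal H(I_j)+O(n).$$
Adding these six bounds gives
$$\sum_j[\mathcal H(I_j)-\mathcal H(X_j)]\le2\gamma n\sqrt L+O(n).\tag{8}$$

Write $\approx$ for equality up to $O(n\sqrt L)$. Since $\mathcal H(I_j)\ge\mathcal H(X_k)-O(n)$ for $k\ne j$, the six entropies in (8) agree to this accuracy. The rate bounds then force them to be $\approx nL/2$, and force $\mathcal H(g_1X_1+X_2+X_3)\approx nL$.

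By (1), within a sum of independent vectors we may replace $X_2+X_3$ by $X_2$ at a cost of $O(n\sqrt L)$. At the same cost we may exchange $X_2$ with $X_1$ or $X_3$, also after multiplying them by $g_1$. Hence $\mathcal H(g_1X_j+X_j')\approx nL$ for each $j$.

Put $X=(X_1,X_2,X_3)+Z\in\mathbb R^{3n}$, and define
$$T(x_1,x_2,x_3)=(x_2,x_3,\lambda x_1),\qquad \mathfrak d(S)=h(S+TS')-h(S)\ge0.$$
Note that $T^3=\lambda$. We have shown that
$$\mathfrak d(X)\le2\gamma n\sqrt L+O(n),\qquad\mathcal H(X)\approx\tfrac32nL,\qquad\mathcal H(g_1X+X')\approx3nL.\tag{9}$$

### B. Growth of iterated sums

We now allow vectors to carry side information. Sums are formed from independent copies, and entropies are conditioned on all the side information involved.

Fix a large $\Lambda$ and $t=m^{-4}$. Put $\varepsilon=\Lambda/\sqrt L$ and $k=\lceil\omega t\sqrt L\rceil$. Choose side information $W$ that minimizes $\mathfrak d(X|W)+\varepsilon I(X;W)$ to within $2^{-k}$, and let $S_0=(X|W)$. Then
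$$\mathfrak d(S_0)\le\mathfrak d(X)+1,\qquad I(X;W)=O(nL/\Lambda).\tag{10}$$

For independent $B$ and $C$, apply the chain rule to the pair $(B+TB',C+TC')$, and condition further on $B+C$ and $B'+C'$. This gives
$$\mathfrak d(B+C)+\mathfrak d(B\,|\,B+C)\le\mathfrak d(B)+\mathfrak d(C).$$
Take $B=T^pS_0$. The functional $\mathfrak d$ is $T$-invariant, and revealing $B+C$ adds $h(B+C)-h(C)$ nats of side information. By the choice of $W$,
$$\mathfrak d(C+T^pS_0)-\mathfrak d(C)\le\varepsilon\,[h(C+T^pS_0)-h(C)]+2^{-k}.\tag{11}$$

Let $S_{j+1}=S_j+TS_j'$. Thus $S_j$ contains $\binom jp$ copies of $T^pS_0$ for each $p$. Adding these one at a time in (11) gives, for $j\le k$,
$$h(S_{j+1})-h(S_j)=\mathfrak d(S_j)\le\mathfrak d(S_0)+\varepsilon[h(S_j)-h(S_0)]+1 .$$
Therefore $\mathfrak d(S_j)\le(\mathfrak d(X)+2)e^{\varepsilon j}$. By (1) and (9),
$$\frac{\mathcal H(S_k)-\mathcal H(S_0)}{3nL}\le\frac{h(S_k)-h(S_0)}{3nL}\le\frac23\,\omega\gamma t\,e^{\Lambda\omega t}+o(1).\tag{12}$$
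Also, (1) and (2) give
$$\mathcal H(S_k-S_k')\le\mathcal H(S_k)+2\mathfrak d(S_k)+O(n)=\mathcal H(S_k)+O(n\sqrt L).\tag{13}$$

### C. A dimension category of random vectors

Work on an uncountable product of unit intervals, so that any given random vector can be extended to any prescribed joint law. Let $\mathbb G$ be the group of sequences of random vectors $B_L\in\mathbb R^{3n}$ with $\mathbb E\|B_L\|^2\le ne^{2L+o(L)}$. Call a sequence *negligible* if $\mathbb E\|B_L\|^2\le ne^{o(L)}$.

Call a subgroup $\mathbb B\subset\mathbb G^s$ *admissible* if it contains the negligible sequences and membership in it depends only on the laws of the $B_L$. Set
$$\dim\mathbb B=\sup_{B\in\mathbb B}\ \lim\frac{\mathcal H(B_L)}{3nL}.$$
Admissibility is preserved by sums, intersections, products and coordinate projections. For a coordinate projection $\mathrm{pr}:(B,C)\mapsto B$,
$$\dim\mathbb B=\dim\mathrm{pr}\,\mathbb B+\dim\{C:(0,C)\in\mathbb B\}.\tag{14}$$

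To prove "$\le$", take $(B,C)\in\mathbb B$ and a conditionally independent copy $(B_1,C_1)$ given $\lfloor B\rfloor$. Then $(0,C-C_1)\in\mathbb B$, and $\mathcal H(C-C_1)\ge\mathcal H(B,C)-\mathcal H(B)-O(n)$.

To prove "$\ge$", take independent elements $(B,C)$ and $(0,C_1)$ of $\mathbb B$. Then $\mathcal H(B,C+C_1)\ge\mathcal H(B)+\mathcal H(C_1)-O(n)$.

Consider the quotients of admissible groups by admissible subgroups, with the homomorphisms whose graphs are admissible. They form an abelian category. By (14), applied to graphs, the difference of dimensions is an additive isomorphism invariant. Construction 2 of Section IV-A turns this into a dimension category.

Let $N$ be $\mathbb G$ modulo the negligible sequences. It is an $\mathcal O/\varpi$-module of dimension 1.

### D. Proof of the converse

Let $B_w$ have the law of $X$ given $W=w$. Let $\Sigma_M$ be the sum of $M$ copies of $S_0$, and put $\rho_M(w)=I(B_w;B_w+\Sigma_M)$. By (1), $h(\Sigma_M)$ is concave in $M$. Hence, for $M\le2^k$,
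$$\mathbb E\rho_M(W)=h(\Sigma_{M+1})-h(\Sigma_M)\le\frac{h(\Sigma_{M+1})-h(S_0)}M=O(nL/M).$$

Call $w$ *good* if $\mathbb E\|B_w\|^2\le nL^2e^{2L}$ and $\rho_M(w)\le nL^3/M$ for every power of two $M\le2^k$. Bad values have probability $o(1)$. By the Gaussian entropy bound and Jensen's inequality, they contribute $o(nL)$ to the conditional entropies $\mathcal H$.

Let $U\subset N$ be the $A_0$-module generated by all sequences whose laws are those of good $B_w$. By (9) and (10),
$$\dim U\ge\lim\frac{\mathcal H(S_0)}{3nL},\qquad\dim(U+g_1U)\ge1-O(1/\Lambda).\tag{15}$$
We claim that
$$\dim A_tU\le\lim\frac{\mathcal H(S_k)}{3nL}.\tag{16}$$

Consider a finite sum of vectors with good laws, arbitrarily dependent, with coefficients in $A_t$. Multiply it by a suitable integer and monomial, which are units of $\mathcal O$. By the choice of $\Pi$, the result $C$ is a sum of $e^{o(\sqrt L)}$ terms $\pm2^j\lambda^iB$ with $B$ of good law, where for some fixed $\zeta>0$,
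$$j\ge0,\qquad4^j\le\binom k{3i}e^{-\zeta\sqrt L}.$$

Split each term into $2^j$ equal pieces $\pm\lambda^iB$. Give each piece its own block of $M$ summands $\pm\lambda^iS_0$ from $S_k-S_k'$, where $M$ is a power of two of order $2^je^{\zeta\sqrt L/2}$. The last display shows that there are enough summands.

The blocks act as independent noises. Whatever the dependence among the pieces, subadditivity of mutual information over these noisy observations gives
$$I(C;C+S_k-S_k')\le e^{o(\sqrt L)}\,nL^3e^{-\zeta\sqrt L/2}=o(n).$$
So $\mathcal H(C)\le\mathcal H(C+S_k-S_k')\le\mathcal H(S_k-S_k')+o(n)$, and (13) proves (16).

By (9), (12) and (16), $\dim U\le\frac12+O(t)$. Theorem 2, combined with (12), (15) and (16), now yields
$$\tfrac23\,\omega\gamma t\,e^{\Lambda\omega t}\ge t\,(1-O(1/\Lambda))-o(t).$$
Let $t\to0$, then $\Lambda\to\infty$, and then $\omega\downarrow\sqrt6$. This gives $\gamma\ge\sqrt6/4$ and completes the proof of Theorem 1. ∎

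## VI. Concluding Remarks

Alignment among three users with generic constant gains costs $(\frac{\sqrt3}4+o(1))\sqrt{\ln\mathrm{SNR}}$ nats. Neither high-dimensional lattices nor any other block codes reduce this constant.

The result is asymptotic, and the proof gives no rate for the $o(1)$ term. For $K\ge4$, averaging over triples of users shows that the loss is at least $(\frac{K\sqrt3}{12}-o(1))\sqrt{\ln\mathrm{SNR}}$, but we do not expect this bound to be tight. Section IV relies on $\Pi$ being two-dimensional, which reflects the single parameter $\lambda$ of the three-user channel.

## Appendix A: Proof of Lemma 1

We use three classical facts about a real polynomial $f$ of degree $d$ on an interval $J$ [20].

- The set where $|f|\le\eta\sup_J|f|$ has measure at most $4\eta^{1/d}|J|$ (Remez).
- $\sup_J|f'|\le2d^2|J|^{-1}\sup_J|f|$ (Markov).
- If $f$ is monic, then $\sup_J|f|\ge(|J|/4)^d$ (Chebyshev).

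Let $\lambda$ range over a compact interval $J_0$ not containing 0. There these facts apply to $\mathcal P(y)$ up to factors $e^{O(y)}$.

*Parts (a) and (b).* Fix integers $y$ and $0\le s\le y^2$. Call $\lambda$ bad if some nonzero $f\in\mathcal P(y)$ has $|f(\lambda)|\le e^{-s}$, but none has $e^{-s-y^{1.1}}<|f(\lambda)|\le e^{-s}$.

For a bad $\lambda$ and such an $f$, let $J$ be the component of $\{|f|\le e^{-s}\}\cap J_0$ containing $\lambda$. Either $|f|=e^{-s}$ at an endpoint of $J$, or $J=J_0$. In both cases $\sup_J|f|\ge e^{-s-O(y)}$.

Every bad point of $J$ has $|f|\le e^{-s-y^{1.1}}$. By Remez, bad points fill at most a fraction $e^{-\Omega(y^{0.1})}$ of $J$. The finitely many intervals $J$ have a subcover of multiplicity at most two. So the bad set has measure $e^{-\Omega(y^{0.1})}$, and almost every $\lambda$ is bad for only finitely many $(y,s)$.

Fix such a $\lambda$. Suppose a nonzero $f\in\mathcal P(y)$ has $|f(\lambda)|\le e^{-S}$ with $S\le y^2$. By pigeonhole this always happens for some $S=y^2/2-O(y)$.

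For each integer $0\le s\le S$, some element of $\mathcal P(y)$ then has absolute value in $[e^{-s},e^{-s+O(y^{1.1})}]$. Multiply it by an element of $\mathcal P(\lceil y^{0.6}\rceil)$, chosen by the same property, and then by $2^{-j}$ with $j=O(y^{0.66})$. This gives $f_s\in\mathcal P(y+o(y))$ with $|f_s(\lambda)|\in[e^{-s},2e^{-s}]$.

Greedy expansion in the $f_s$ uses bounded integer digits. It shows that the values of $\mathcal P(y+o(y))$ are $O(e^{-S})$-dense in $[-1,1]$. This proves (a). Comparison with the cardinality of $\mathcal P(y+o(y))$ gives $S\le(\frac12+o(1))y^2$, which is (b).

*Part (c).* Cover $J_0$ by consecutive intervals $J$ of length $e^{-\sigma L}$. Since $\sigma a(a+1)<(a+1)^2$, pigeonhole gives a nonzero $F\in\mathcal P((a+1)\sqrt L)$ whose $j$th Taylor coefficient at the center of $J$ is at most $e^{-\sigma(a-j)L}$ for each $j<a$. Then $\sup_J|F|\le e^{-a\sigma L+O(\sqrt L)}$.

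By Remez, $|F(\lambda)|\ge e^{-L^{3/4}}\sup_J|F|$ outside a fraction $e^{-\Omega(L^{1/4})}$ of $J$. Markov's inequality bounds the derivatives, and Borel–Cantelli finishes the proof. ∎

## Appendix B: Proofs of Lemmas 2 and 3

*Proof of Lemma 2.* Let $\tilde A_k$ be the $\mathbb Q$-span of the sequences of Laurent polynomials in $x,y$ with integer coefficients of size $e^{o(\sqrt L)}$ and support in $(k+o(1))\sqrt L\,\Pi$. Setting $y=2$ maps $\tilde A_k$ onto $A_k$. The kernel is $(y-2)\tilde A_k$, since dividing by $y-2$ enlarges neither the largest coefficient nor the convex hull of the support. It therefore suffices to prove exactness for $\tilde A$.

Write $\Pi=\rho\Pi_0$ with $\Pi_0$ a lattice polygon. The graded domain
$$\mathbb T=\bigoplus_{j\ge0}\mathbb Q[j\Pi_0\cap\mathbb Z^2]$$
has Krull dimension 3 and is generated in degree 1. Let $\iota\in\mathbb T_1$ correspond to the origin. By Noether normalization, $\mathbb T$ is finite over $\mathbb Q[\alpha,\beta,\iota]$ for some $\alpha,\beta\in\mathbb T_1$. Map $\mathbb T_1$ into $\tilde A_\tau$ by $w\mapsto(x,y)^{Mw}$, where $M=\lfloor\tau\rho\sqrt L\rfloor$.

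Any cycle of degree $k$ lies in the subcomplex with supports $(\kappa-i)M\Pi_0$, $0\le i\le3$, for some $\kappa=k/\tau+o(1)$. This subcomplex splits according to exponents modulo $M$. Each summand is the degree-$\lfloor\kappa\rfloor$ Koszul complex of a module
$$\bigoplus_j\mathbb Q\big[\mathbb Z^2\cap((j+\kappa_0)\Pi_0-w)\big],\qquad\kappa_0\in[0,1),\ w\in[0,1)^2 .$$
The edges of $\Pi_0$ are rational, so only finitely many such modules occur. Each is finitely generated over $\mathbb T$. Their Koszul homology thus vanishes beyond a common degree. For fixed $k/\tau$, preimages are given by finitely many rational matrices, which preserve the bound on coefficients. ∎

*Proof of Lemma 3.* By Lemma 1(a), for $k>\sqrt{2\ell}$ the values of $A_k$ cover $[-1,1]$ modulo $\varpi^\ell$. The same lemma gives $e\in A_0$ with $e(\lambda)\sim\exp(-L^{2/3})$. All values of $A$ are at most $e^{O(\sqrt L)}$, so (b) follows. It also follows that $\hat A/\mathfrak a_\ell=\mathcal O/\varpi^\ell$.

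For (a), note that $A_kW$ is stable under all scalars of size at most $\exp(-L^{2/3})$. Those of valuation zero act injectively on it, hence bijectively. Every element of $\mathcal O$ is a ratio of two such scalars, with a denominator of valuation zero. So $A_kW$ is a submodule.

For (c), take $Q$ of valuation 1. We construct $P$ with $\operatorname{val}P\ge\ell+1$ and $|P'(\lambda)|\ge\frac12$. Start from an integer polynomial $qx-p$ with $q\ge1$ and value at most $e^{-s_0}$, where $s_0$ is a large constant.

Given $|P(\lambda)|\le e^{-s}$, choose $f,g\in\mathcal P(O(\sqrt s))$ whose values approximate $\sqrt{|P(\lambda)|}$ to within $e^{-3s}$. Replace $P$ by the appropriate $P\pm fg$. The value drops below $e^{-2s}$, while the derivative changes by at most $e^{-s/2+O(\sqrt s)}$. Repeated doubling of $s$ gives the required $P\in A$.

Now let $Q_*$ be $Q$ or $Q^\ell$, and let $F\in A$ have $\operatorname{val}F\ge\operatorname{val}Q_*$. After multiplication by units, $P,Q_*,F$ are sequences of integer polynomials. Let $1/\Theta$ be the largest of their absolute values at $\lambda$. For $f$ among these three, obtain $f^\flat$ by rounding the coefficients of $\Theta\,(f(x)-f(\lambda))/(x-\lambda)$. Put
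$$[f,g]=f^\flat g-g^\flat f.$$
The large terms cancel, so $[f,g]$ has integer coefficients of size $e^{O(\sqrt L)}$ and lies in $A$. The value of $[P,Q_*]$ at $\lambda$ is $(1+o(1))\Theta P'(\lambda)Q_*(\lambda)$, which has valuation zero. The identity
$$[P,Q_*]F+[Q_*,F]P+[F,P]Q_*=0$$
therefore shows that $F\in(P,Q_*)\hat A$.

Finally, the monomials $P^iQ^{j-i}$ generate $\mathfrak a^j/\mathfrak a^{j+1}$ over $\mathcal O/\varpi$, and they map to a basis of $(\varpi,z)^j/(\varpi,z)^{j+1}$. This gives the stated isomorphism. ∎

## Appendix C: Proof of Lemma 4

Here $o(1)$ refers to $m\to\infty$ along a sequence on which Theorem 2 fails by a fixed margin. Put $t=m^{-4}$, $\delta=2/m$ and $\xi=m^{-2}$.

### A. An almost extremal pair

A *pair* $\mathbf U=(U,U^+)$ in $N$ consists of $A_0$-submodules with $A_tU\subset U^+$. Its perimeter and size are
$$\partial\mathbf U=\frac{\dim U^+-\dim U}t,\qquad|\mathbf U|=\frac{\dim U+\dim U^+}2 .$$
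For a submodule $N_1$, both are additive over the subpair $\mathbf U\cap N_1$ and the quotient pair $\mathbf U/N_1$.

**Lemma 6.** *There is a fixed $\gamma_0>0$ such that, for each $m$ in the sequence, there are a pair $\mathbf U$ in some $N$ of dimension 1 and a number $\epsilon\in[0,2]$ with the following properties. Write $v=\dim U$ and $\Delta=\partial\mathbf U$.*

*(a) $\Delta\le2v-\gamma_0+o(1)$.*

*(b) $\dim(U\cap N_1)\le(\frac12+\xi)\dim N_1$ for every submodule $N_1$.*

*(c) For every pair $\mathbf W=(W,W^+)$ with $W\subset U^+$ and $U\subset W^+$,*
$$\partial\mathbf U-\partial\mathbf W\le(\epsilon+\delta)(|\mathbf U|-|\mathbf W|)+O(t^6)\quad\text{if }\mathbf W\subset\mathbf U,$$
$$\partial\mathbf W-\partial\mathbf U\ge(\epsilon-\delta)(|\mathbf W|-|\mathbf U|)-O(t^6)\quad\text{if }\mathbf W\supset\mathbf U.$$

*Proof.* Define
$$s^+_\theta(\mathbf U)=\max_{N_1}\big(|\mathbf U\cap N_1|-\theta\dim N_1\big),\qquad s^-_\theta(\mathbf U)=s^+_\theta(\mathbf U)-|\mathbf U|+\theta\dim N.$$
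These measure excess density in submodules and deficient density in quotients. The maximum is attained: the function is supermodular, so if $N_i$ is within $2^{-i}$ of the supremum, then $\sum_j\bigcap_{i\ge j}N_i$ attains it.

Call the numbers $\frac12\pm j\xi$, $1\le j\le m$, *breakpoints*, and put
$$J=\partial+\delta\sum_{j=1}^m\big(s^+_{1/2+j\xi}+s^-_{1/2-j\xi}\big).$$
On passing to a subpair or quotient pair, $J-\partial$ changes by at most a constant times the dimension removed from $N$. Let $J_*\in[0,1]$ be the infimum of $J/\dim N$ over all pairs in all dimension categories.

For a unit $g$ and $\theta_-<\frac12<\theta_+$, comparing $U$ with $gU$ in each submodule and quotient gives
$$2s^+_{\theta_+}\le\dim(U\cap gU)+t\,\partial\mathbf U,\qquad2s^-_{\theta_-}\le\dim N-\dim(U+gU).$$
Hence
$$J(\mathbf U)\le(1+t)\,\partial\mathbf U+\dim N-2[\dim(U+gU)-\dim U].$$
Applied to the counterexample $(U,A_tU)$, this gives $J_*\le1-\gamma_0+o(1)$ for a fixed $\gamma_0>0$.

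Take a pair with $J\le(J_*+t^7)\dim N$. If $N_1$ attains $s^+_{\theta_0}$, then $s^+_\theta(\mathbf U/N_1)=0$ for $\theta\ge\theta_0$ and $s^-_\theta(\mathbf U\cap N_1)=0$ for $\theta\le\theta_0$. It follows that $J(\mathbf U)\ge J(\mathbf U\cap N_1)+J(\mathbf U/N_1)$, so one nonzero piece is equally close to extremal.

Splitting at each breakpoint in turn, we may assume that $s^-_a=s^+_b=0$, where $a<b$ are consecutive among $0$, $1$ and the breakpoints. Passing to the opposite category preserves $J$ and exchanges $s^+_\theta$ with $s^-_{1-\theta}$. So we may also assume $b\le\frac12+\xi$, which gives (b). Rescale so that $\dim N=1$. Since $s^-_\theta\ge\theta-|\mathbf U|$, we have $J\ge\Delta+1-2v-o(1)$, which gives (a).

For (c), compare $\mathbf U$ with its subpairs and quotient pairs, all of which obey the bound $J_*$. This gives
$$\partial(\mathbf U\cap N_1)\le O(\dim N_1)+t^7,\qquad\partial(\mathbf U/N_1)\le O(\dim N/N_1)+t^7.$$
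Consequently, for $\mathbf W$ as in (c),
$$\dim(W\cap N_1)\le(b+O(t))\dim N_1+t^7,$$
$$\dim\big((W^++N_1)/N_1\big)\ge(a-O(t))\dim (N/N_1)-t^7.\tag{17}$$

Obtain $\tilde J$ from $J$ by substituting $s^+_\theta=0$ for $\theta>b$ and $s^-_\theta=0$ for $\theta<a$. Then
$$\tilde J(\mathbf W)=\partial\mathbf W-\epsilon|\mathbf W|+\text{const}\cdot\dim N+\delta s^+_b(\mathbf W)+\delta s^-_a(\mathbf W),$$
where $\epsilon$ is $\delta$ times the number of breakpoints in $[b,\frac12)$.

From $\mathbf W$, first factor out a submodule attaining $s^+_{b+\xi}$. Then pass to a submodule attaining $s^-_{a-\xi}$. On what remains, $\tilde J=J$. By (17), a removed piece of dimension $d$ has perimeter at least $(2\xi/t-O(1))d-2t^6$. Since $\xi/t\to\infty$, this outweighs the $O(d)$ change in the other terms. Therefore
$$\tilde J(\mathbf W)\ge J_*-O(t^6)\ge\tilde J(\mathbf U)-O(t^6).$$
If $\mathbf W\subset\mathbf U$, then $s^+_b(\mathbf W)=0$ and $s^-_a(\mathbf W)\le|\mathbf U|-|\mathbf W|$. The case $\mathbf W\supset\mathbf U$ is symmetric. This proves (c). ∎

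### B. Growth of the unfolded module

Pass to a subsequence along which $v,\Delta,\epsilon$ converge, and put $r=\epsilon\Delta$. Let $\tau=t^3$ and take $\alpha,\beta,\iota$ from Lemma 2. Degrees now lie in $\tau\mathbb N$, and all estimates are uniform over bounded degrees.

Let $V_k=A_kU$. Lemma 6(c), applied to $(U,V_t)$, gives $\dim U^+/V_t=O(t^7)$.

Let $G$ be the graded module over $\mathcal R=\bigoplus A_k$ generated by $U$ in degree 0, subject only to those relations of $\bigoplus V_k$ that have degree at most $t$. Thus $G_k=V_k$ for $k\le t$.

By Lemma 2, $G$ is generated over the polynomial ring $\mathbb S=\mathbb Q[\alpha,\beta,\iota]$ in degrees below $c\tau$. In particular each $G_k$ is finite-dimensional. Its first Koszul homology over $\mathbb S$ vanishes in degrees at least $t+c\tau$. Indeed, that homology lies between the first homology of $\mathcal R\otimes U$ and the zeroth homology of the module of relations.

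Put $D=G/\iota G$. For a graded subquotient $C$ of $D^2$, write $\|C\|(k)=\dim C_k/\tau$.

**Lemma 7.**

*(a) $\dim G_k=v+\Delta k+rk^2/2+o(1)$, and $\|D\|(k)=\Delta+rk+o(1)$ for $k\ge t$. Over any bounded range of degrees, the kernels of $\iota$ on $G$ have total dimension $o(1)$.*

*(b) For every graded submodule $E\subset D^2$ and all $t\le k\le l$,*
$$\frac{\|E\|(k)}{1+\epsilon k}\le\frac{\|E\|(l)}{1+\epsilon l}+o(1).$$

*Proof. Step 1: concavity.* Suppose $\alpha C_k+\beta C_k=C_{k+\tau}$ and $\alpha,\beta$ have no joint kernel on $C_{k-\tau}$. The Koszul complex of $(\alpha,\beta)$ then gives
$$\|C\|(k-\tau)+\|C\|(k+\tau)\le2\|C\|(k).\tag{18}$$
To *prune* a graded module at $l$ is to divide it by its largest graded submodule that vanishes in degree $l$. After pruning an $\mathcal R/\iota$-module, $\alpha$ and $\beta$ have no joint kernel in degrees up to $l-c\tau$, by Lemma 2.

Let $C$ be a quotient of $D$ pruned at $l\ge t$, and let $q=\|C\|$. By (18), $q$ is concave on $[c\tau,l-c\tau]$. At the two ends,
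$$q(0)\le(1+O(t^2))\,q(c\tau),\qquad q(l)\le(1+O(t^2))\,q(k)\quad(l-c\tau\le k\le l).\tag{19}$$
For the first bound, apply (18) to the $\mathbb Q[\alpha,\beta]$-module generated by $C_0$. For the second, prune $C$ further at $l$ as a $\mathbb Q[\alpha,\beta]$-module. In each case we get a nonnegative concave function on an interval of length at least $t-c\tau$.

*Step 2: quotients.* The kernels of $G_0\to C_0$ and $G_t\to C_t$ form a pair to which Lemma 6(c) applies. Hence
$$q(t)-q(0)\le t(\epsilon+\delta)\frac{q(0)+q(t)}2+O(t^4).$$
Let $\psi(k)=1+(\epsilon+\delta+C_0^*t)k$, with $C_0^*$ a sufficiently large constant. With (19), we obtain $q(t)/\psi(t)\le q(c\tau)/\psi(c\tau)+O(t^4)$. It follows that
$$\frac{q(l)}{\psi(l)}\le(1+O(t^2))\frac{q(k)}{\psi(k)}+O(t^3),\qquad c\tau\le k\le l,\quad l\ge t.\tag{20}$$
For $k=c\tau$, use concave extrapolation and (19). For $k\ge l-c\tau$, use (19) alone. Concavity covers the remaining $k$. Pruning preserves degree $l$ and can only reduce the other degrees, so (20) holds for every quotient of $D$.

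*Step 3: the second difference.* Put $d(k)=(\dim V_k-\dim V_{k-\tau})/\tau$. This is $\|\cdot\|$ of a quotient of $D$, and equals $\|D\|(k)$ for $k\le t$. Its mean over $(0,t]$ is $\Delta+O(t^6)$. Averaging (20) gives
$$d(l)\le\|D\|(l)\le\Delta\,\psi(l)/\psi(t/2)+O(t^2),\qquad l\ge t.\tag{21}$$

Lemma 6(c), applied to $(V_t,V_{2t}+U^+)$, shows that the mean of $d$ over $(t,2t]$ is at least $\Delta(1+\epsilon t)-o(t)$. Thus (21) is tight to within $o(t)$ at all but an $o(1)$ fraction of these degrees. Choose one tight degree in $[1.1t,1.2t]$ and another in $[1.8t,1.9t]$. Between them there is a degree $u$ with
$$d(u+\tau)-d(u)\ge(r-o(1))\tau,\qquad d(u+\tau)\ge\Delta-o(1),\tag{22}$$
where the second bound uses (20).

*Step 4: the lower bound.* Let $K$ be the kernel of $V_u\otimes\mathbb S_1\to V_{u+\tau}$. By the vanishing of Koszul homology noted above, $G_{u+j\tau}$ maps onto the cokernel of
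$$K\otimes\mathbb S_{j-1}\to V_u\otimes\mathbb S_j.$$
The kernel of this map contains a copy of $V_{u-\tau}\otimes\mathbb S_{j-2}$, through
$$y\otimes f\mapsto\sum\operatorname{sgn}(s_1,s_2,s_3)\,(s_1y\otimes s_2)\otimes s_3f.$$
The sum runs over the orderings of $(\alpha,\beta,\iota)$. To see that this is injective, take the component $s_2=\beta$ and the highest power of $\alpha$ in $f$, and use that $\iota$ is injective on $V$.

Counting dimensions, $\dim G_k$ for $k\ge u$ is at least the quadratic that interpolates $\dim V$ at $u-\tau$, $u$ and $u+\tau$. By (22),
$$\dim G_k\ge v+\Delta k+rk^2/2-o(1).$$
On the other hand,
$$\dim G_k-\dim G_{k-\tau}=\tau\|D\|(k)-\dim\ker(\iota|G_{k-\tau}).$$
Sum this identity and compare with (21). This proves (a), with the estimate for $\|D\|$ holding in the mean. By (20) it holds pointwise.

For $E\subset D$, apply (20) to $D/E$ to obtain (b). A submodule of $D^2$ is an extension of two submodules of $D$, so (b) holds in general. ∎

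### C. Koszul homology and passage to the limit

Fix a regular pair $f_1,f_2$ of degree $p=jp_0$. The element $e$ acts bijectively on $U$, hence on $G$. The lower-order terms of $f_1,f_2$ act as zero on $D$. Lemma 2 at scale $p_0$ therefore gives a constant $l_0$ with two properties:

- $f_1D_l+f_2D_l=D_{l+p}$ for all $l\ge l_0$.
- The joint kernel of $f_1,f_2$ on $D$ is killed by the degree-$l_0$ part of $\mathcal R$.

Apply Lemma 7(b) to the submodule generated by one degree of this joint kernel. It shows that the joint kernel has $\|\cdot\|(k)=o(1)$ for $k\ge t$.

We lift such bounds from $D$ to $G$ as follows. Let $K$ be the kernel of either Koszul map on $G$, and $\bar K$ the corresponding kernel on $D$. The snake lemma and Lemma 7(a) give
$$\dim K_k\le\dim K_0+\sum_{t\le l\le k}\tau\|\bar K\|(l)+o(1).\tag{23}$$

If the sum is $o(1)$ for $k=2$, then $\dim K_0=o(1)$. Indeed, $A_2K_0$ is a submodule of $N$ or $N^2$ by Lemma 3(a), and its dimension is at most $\dim K_2$. Lemma 6(b) extends to $U^2\subset N^2$ by filtering, so
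$$\dim K_0\le(\tfrac12+\xi)\dim K_2\le(\tfrac12+\xi)\dim K_0+o(1).$$
In particular, the joint kernel of $f_1,f_2$ on $G_k$ has dimension $o(1)$.

Now assume that the limit of $r$ is positive. Put $\mu=1/\lim\epsilon$ and assume $p\ge\mu+2$. Let $K\subset G^2$ and $\bar K\subset D^2$ be the modules of 1-cycles. We claim that
$$\|\bar K\|(k)\le r(\mu+k-p)_++o(1),\qquad k\ge t.\tag{24}$$

For large fixed $l$, surjectivity and Lemma 7(a) give
$$\|\bar K\|(l)=r(\mu+l-p)+o(1)=\|D\|(l-p)+o(1).$$
So the boundary map $D_{l-p}\to\bar K_l$ has kernel and cokernel of dimension $o(\tau)$.

Let $E$ be the submodule generated by $\bar K_k$, and fix a large $l>k+1$. Apply Lemma 7(b) to the preimage of $E$ under the boundary map. For some $\varrho\le r+o(1)$, we obtain
$$\|E\|(l)=\varrho(\mu+l-p),\qquad\|E\|(l+1)\ge\varrho(\mu+l+1-p)-o(1).$$
By Lemma 7(b), pruning $E$ at $l+2$ changes $\|E\|$ by $o(1)$. By (18), it makes $\|E\|$ concave on $[k+c\tau,l+1]$. Extrapolating backwards gives
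$$\|E\|(k+c\tau)\le\varrho(\mu+k-p)+o(1).$$
A last use of Lemma 7(b) proves (24).

Since $p\ge\mu+2$, (23) and (24) give $\dim K_0=o(1)$, and then
$$\dim K_k\le r(\mu+k-p)^2/2+o(1),\qquad k\ge p.$$
The boundaries in degree $k$ have dimension $\dim G_{k-p}+o(1)$. By Lemma 7(a), the first Koszul homology in that degree has dimension at most $r\mu^2/2-v+o(1)$.

Finally, take the ultraproduct over $m$, and then the direct limit of the $G_k$ over integers $k$. By Lemma 2 with $\tau=1$, the resulting $A$-module is generated by one level. It maps onto the ultraproduct $N_0$ of the submodules $A_2U$, and $\dim N_0\ge2v$ by Lemma 6(b). The inequality $\Delta<2v$ follows from Lemma 6(a), and the growth bound from Lemma 7(a). Homology commutes with both limits, so the two Koszul estimates give parts (c) and (d) of Lemma 4. ∎
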